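\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The minimum mean-weight cycle in a random digraph: \\ limit laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-.4in}
\begin{abstract}
We study the cycle of smallest mean weight in the complete directed graph on $n$ vertices with independent exponential edge weights. With probability bounded away from zero this cycle is long. Ding, Sun, and Wilson showed that its mean weight is then $(en)^{-1}(1 + \pi^2/(2\log^2 n) + O(\log^{-3} n))$ and that its length has order $\log^3 n$. We find the limit laws in this regime. The fluctuations of the weight follow Landau's distribution, the length is asymptotically exponential with mean $\pi^{-2}\log^3 n$, and the joint limit has an explicit Laplace transform. We also determine the profile of the associated max-plus eigenvector.
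\end{abstract}

\section{Introduction}

For each ordered pair $(u,v)$ in $\{1, \dots, n\}$, let $X_{uv}$ be an independent exponential random variable with mean one, viewed as the weight of an edge from $u$ to $v$. The mean weight of a directed cycle is its total weight divided by its number of edges. Loops count as cycles of length one. Let $W_n$ be the smallest mean weight of a cycle, and let $K_n$ be the length of the cycle that attains it. Computing $W_n$ is a classical problem of combinatorial optimization \cite{karp}, and $W_n$ is the eigenvalue of the matrix $(X_{uv})$ in min-plus algebra \cite{bcoq}.

Mathieu and Wilson \cite{mw} discovered that there are two regimes. The numbers of cycles of lengths $k = 1, 2, \dots$ with mean weight below $1/(en)$ are asymptotically independent Poisson variables with means $k^{k-1}e^{-k}/k!$. These means add up to one, and the event $\cE_n = \{enW_n > 1\}$ satisfies
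\begin{equation}\label{MW}
\lim_{n \to \infty} \P(\cE_n) = 1/e.
\end{equation}
(In \cite{mw} loops are excluded, which multiplies the limit by $e^{1/e}$.) Outside $\cE_n$, the optimal cycle has bounded length, and \cite{mw} gives the limit laws of its weight and its length. The regime $\cE_n$, called supercritical, is more delicate. Ding, Sun, and Wilson \cite{dsw} proved that on $\cE_n$,
\begin{equation}\label{DSW}
enW_n = 1 + \frac{\pi^2}{2 \log^2 n} + O\Big(\frac{1}{\log^3 n}\Big), \qquad K_n \asymp \log^3 n,
\end{equation}
both in the sense of tightness. As far as we know, no sharper result is available, and neither quantity was known to have a limit law. The related problem of long paths with small mean weight is studied in \cite{aldous, ding, dg, ah}.

In this paper we obtain the limit laws in the supercritical regime. Part of the analysis resembles the work of Berestycki, Berestycki, and Schweinsberg \cite{bbs3} on critical branching Brownian motion with absorption. There, a cutoff is placed near the right-most particle, and the particles below it are shown to follow a profile which is an exponential times a sine. We obtain an analogous profile for the entries of an eigenvector instead of the particles of a branching process.

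\subsection{Main results}

The centering involves one constant that is not in closed form. Lemma \ref{wave} shows that the delay equation
$$w'(x) = -e^{-1}\big(1 - e^{-w(x-1)}\big), \qquad x \in \R,$$
has exactly one solution such that $w(x) + x/e$ converges as $x \to -\infty$ and, for some $\omega > 0$, we have $e^x w(x) - \omega x \to 0$ as $x \to \infty$. Let
\begin{equation}\label{xidef}
b = \log \frac{\omega^2}{2} - \frac13, \qquad \xi_n = \frac{\log^3 n}{\pi^2}\Big(1 + \frac{\pi^2}{2\log^2 n} - enW_n\Big) - b, \qquad \zeta_n = \frac{\pi^2 K_n}{\log^3 n}.
\end{equation}
Landau's distribution is the totally asymmetric $1$-stable law whose Laplace transform is $s^s$ for $s > 0$.

\begin{Theo}\label{weightthm}
Conditionally on $\cE_n$, the law of $\xi_n$ converges in total variation to Landau's distribution as $n \to \infty$.
\end{Theo}

The next theorem gives the law of the length, and its dependence on the weight.

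\begin{Theo}\label{lengththm}
Conditionally on $\cE_n$, the pair $(\xi_n, \zeta_n)$ converges in distribution to a pair $(\xi, \zeta)$ with
\begin{equation}\label{joint}
\E\big[e^{-s\xi}; \, \zeta > \ell \big] = e^{-\ell}(s + \ell)^s, \qquad \ell \geq 0, \ s > -\ell.
\end{equation}
In particular, $\pi^2 K_n/\log^3 n$ converges to an exponential random variable with mean one.
\end{Theo}

The limit can be constructed as follows. Let $(\alpha_i)$ be the points of a Poisson process on $(0, \infty)$ with intensity $\alpha^{-2} d\alpha$, let $\gamma$ be Euler's constant, and put
$$\xi = \lim_{\varepsilon \to 0} \Big( \sum_{\alpha_i > \varepsilon} \alpha_i - \log \frac{1}{\varepsilon} \Big) + \gamma - 1.$$
Give point $i$ a Poisson clock of rate $\alpha_i$, and let $\zeta$ be the first time at which some clock rings for the second time. Given the points, $\zeta > \ell$ has probability $\prod_i (1 + \ell \alpha_i) e^{-\ell \alpha_i}$, and (\ref{joint}) follows from the exponential formula for Poisson processes. We write $G_\ell$ for the density of $\P(\xi \in \cdot \, , \zeta > \ell)$. By Fourier inversion, $G_\ell(z)$ is continuous in $\ell$ and in $z$.

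Our last result concerns the eigenvector. Almost surely there is a vector $(x_v)$, unique up to an additive constant, such that
\begin{equation}\label{eigen}
x_v = \max_u \big( x_u + 1 - X_{uv}/W_n \big) \qquad \mbox{for all } v.
\end{equation}
Let $N(x)$ be the number of entries that exceed $x$.

\begin{Theo}\label{profilethm}
Choose the additive constant so that the median entry is the point where $w = \log 2$. Fix $x \in \R$ and $0 < t < 1$. Conditionally on $\cE_n$, we have in probability
$$\frac{N(x)}{n} \to 1 - e^{-w(x)}, \qquad \frac{N(t \log n)}{n^{1-t} \log n} \to \frac{\omega}{\pi} \sin(\pi t).$$
\end{Theo}

All three theorems remain true, with the same constants, if loops are forbidden. Indeed, if $W_n^\circ$ is the minimum without loops, then the loops leave the optimal cycle and the eigenvector unchanged with conditional probability $e^{-nW_n^\circ}$. This tends to $e^{-1/e}$ uniformly when the rescaled weight is bounded, and $\P(enW_n^\circ > 1) = e^{1/e}\,\P(\cE_n)$.

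\subsection{Ideas behind the proofs}

The proof of (\ref{DSW}) in \cite{dsw} counts cycles whose partial sums stay in a strip. We do not count cycles. Instead we compute the joint density of $W_n$, the eigenvector, and the map that sends $v$ to the maximizer in (\ref{eigen}). This is Lemma \ref{exact}.

The density factorizes when the eigenvector is cut just below its $M$ largest entries, where $M$ is a power of $\log n$ (Proposition \ref{cut}). Read from left to right, the entries below the cut are the jump times of a logistic birth process with a delay. The entries above the cut form a branching random walk killed at the cut, and its total progeny must be exactly $M$.

The two parts are treated by different methods. Below the cut, a second moment estimate shows that $N(x)$ stays very close to a deterministic function, of the form $e^{-x}\sin(\pi x/L)$ over most of its range (Proposition \ref{lower}). Above the cut, a few large families make the total progeny fluctuate according to a $1$-stable law, and we prove a local limit theorem (Lemma \ref{llt}). Each time the optimal cycle, followed backward, crosses the cut, it enters a family chosen in proportion to its size. This turns the length of the cycle into a birthday problem.

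All our estimates are lower bounds on densities. Their limits have total mass $1/e$, so by (\ref{MW}) no upper bounds are needed. The results of \cite{dsw} are not used.

Several ingredients come from earlier work. Heavy-tailed contributions from the edge of a strip, on a time scale equal to the cube of its width, were analyzed in \cite{bbs}. The total progeny of a critical killed branching random walk is studied in \cite{ab, ahz}, and Maillard \cite{maillard} obtained the analogous asymptotics for branching Brownian motion from a traveling wave. Our delay equation is Wright's equation \cite{wright}, and equations of this kind enter Aldous's analysis of the path problem \cite{aldous}. We also use Wilson's algorithm \cite{wilson} and the link between random mappings and birthday problems \cite{cp, pitman}.

\subsection{Heuristic derivation of the width $L$}

Let $c = nW_n$. If the entries in (\ref{eigen}) were independent with distribution function $F$, we would have $F(x) = \exp(-c\int_{x-1}^\infty (1 - F))$. Then $w = -\log F$ would solve
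\begin{equation}\label{wright}
w'(x) = -c\big(1 - e^{-w(x-1)}\big).
\end{equation}
Where $w$ is small, this is close to $w'(x) = -c\,w(x-1)$. If $ec \approx 1 + \theta^2/2$, the relevant solution behaves like $e^{-x}\sin(\theta x)$, so it changes sign at $L = \pi/\theta$. Since $N(x) \approx n w(x)$ cannot be negative, the entries must run out near $L$. This requires $ne^{-L}$ to be of order one, which gives $L = \log n + O(1)$ and the first half of (\ref{DSW}). It is the Brunet--Derrida cutoff argument \cite{bd}.

In \cite{bbs3}, after a change of units, the width and the number $N$ of particles are related by $L = \log N + 3\log\log N$. There $N$ counts the particles present at one time. Here $n$ counts the vertices available over about $L^3$ steps, so $n$ corresponds to $NL^3$ and the iterated logarithm cancels. We will see that $\xi_n$ is, up to $o(1)$, the quantity $L - \log n - b$.

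\subsection{Discussion and open problems}

\emph{Undirected graphs.} The results of \cite{mw, dsw} also cover the undirected complete graph. Ours do not. In that setting an edge may not be traversed back and forth, so the minimum is not given by (\ref{eigen}), and we have no replacement for Lemma \ref{exact}.

\emph{The constant $\omega$.} The proof of Lemma \ref{wave} expresses $\omega$ through two integrals of the solution of (\ref{wright}). We do not know whether it has a closed form.

\emph{Nearly optimal cycles.} The Poisson points $\alpha_i$ should also govern the cycles whose mean weight exceeds $W_n$ by $O(n^{-1}\log^{-3} n)$. It would be interesting to describe how those cycles overlap with the optimal one.

\section{Preliminary estimates}\label{prelim}

We parametrize $c \geq 1/e$ by a small number $\theta \geq 0$, putting
\begin{equation}\label{param}
\mu = \theta\cot\theta, \qquad c = \frac{\theta}{\sin\theta}\, e^{-\mu}, \qquad s_\theta(x) = \frac{\sin(\theta x)}{\theta},
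\end{equation}
with the limiting values at $\theta = 0$. Then $\mu = 1 - \theta^2/3 + O(\theta^4)$ and $ec = 1 + \theta^2/2 + O(\theta^4)$. Let
$$\varrho(x) = \min\{1, e^{-\mu x}\}.$$
The letters $C$ and $C'$ stand for positive constants, not necessarily the same at each occurrence. In this section all constants are uniform over small $\theta$.

\subsection{The linear delay equation}

Let $\Phi$ vanish on $(-\infty, 0)$, with $\Phi(0) = 1$ and $\Phi'(x) = -c\,\Phi(x-1)$ for $x > 0$. If $dg(x) = -c\,g(x-1)\,dx + dE(x)$ for $x > x_0$, then the variation of constants formula \cite{hale} reads
\begin{equation}\label{voc}
g(x) = \Phi(x - x_0)g(x_0) - c\int_{x_0 - 1}^{x_0} \Phi(x - s - 1) g(s)\,ds + \int_{(x_0, x]} \Phi(x-s)\,dE(s).
\end{equation}

\begin{Lemma}\label{fund}
There are numbers $a_\theta = 2 + O(\theta^2)$ and $a_\theta' = 1/3 + O(\theta^2)$ such that for $x \geq 0$,
$$\Phi(x) = a_\theta\, e^{-\mu x} s_\theta(x + a'_\theta) + O(e^{-2x}).$$
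In particular, $|\Phi(x)| + |\Phi'(x)| \leq C(1+x)e^{-\mu x}$.
\end{Lemma}

\begin{proof}
Suppose $\theta > 0$; the case $\theta = 0$ follows by continuity. The Laplace transform of $\Phi$ is $1/(\kappa + ce^{-\kappa})$. A pole with real part at least $-2$ satisfies $|\kappa| \leq ce^2 < \pi$, and it is not real because $c > 1/e$. Separating real and imaginary parts, and using that the expression for $c$ in (\ref{param}) increases on $(0,\pi)$, we find that the only such poles are $\kappa = -\mu \pm i\theta$. Move the inversion contour to the line $\mathrm{Re}\,\kappa = -2$. On this line the transform is $1/\kappa + O(|\kappa|^{-2})$, so the line contributes $O(e^{-2x})$. The residues $e^{\kappa x}/(1 + \kappa)$ add up to
$$2e^{-\mu x}\,\frac{(1-\mu)\cos\theta x + \theta\sin\theta x}{(1-\mu)^2 + \theta^2},$$
which has the stated form.
\end{proof}

\begin{Lemma}\label{perturb}
Let $A \geq 1$ and $-C'A \leq x_0 \leq 0$. Suppose that on an interval $(x_0, x_*]$ with $x_* \leq C'A$,
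$$dg(x) = -c\,\beta(x)\, g(x-1)\,dx + dE(x), \qquad |\beta(x) - \one_{\{x > 0\}}| \leq C'e^{-|x|/4},$$
where $E$ is right-continuous and has bounded variation. Suppose also that $|g| \leq \varepsilon$ on $[x_0 - 1, x_0]$, and that $|E(x') - E(x)| \leq \varepsilon\varrho(x)$ whenever $x_0 \leq x \leq x' \leq \min\{x + 1, x_*\}$. Then $|g| \leq C\varepsilon A^2\varrho$ on $[x_0, x_*]$, where $C$ depends only on $C'$.
\end{Lemma}

\begin{proof}
On $[x_0, 0]$, the integral of $|\beta|$ is bounded, so Gronwall's Lemma gives $|g| \leq C\varepsilon A$. For $x > 0$, apply (\ref{voc}) from $0$ with the forcing $c(1 - \beta(s))g(s-1)\,ds + dE(s)$. Integration by parts on unit intervals bounds the contribution of $E$ by $C\varepsilon A(1+x)e^{-\mu x}$, and the initial terms obey the same bound. Therefore $U(x) = \sup_{-1 \leq s \leq x} |g(s)|e^{\mu s}/(2+s)$ satisfies
$$U(x) \leq C\varepsilon A + C\int_0^x (1+s)e^{-s/4}U(s)\,ds.$$
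Gronwall's Lemma now gives $U \leq C\varepsilon A$.
\end{proof}

\subsection{The traveling wave}

\begin{Lemma}\label{wave}
For small $\theta \geq 0$, equation (\ref{wright}) has a solution $w_\theta$ on $\R$ with the following properties.
\begin{enumerate}
\item[(i)] The function $w_\theta(x) + cx$ is bounded on $(-\infty, 0]$ and converges as $x \to -\infty$. Every solution on a left half-line for which this limit exists is a translate of $w_\theta$.
\item[(ii)] For $x \geq 0$, we have $w_\theta(x) = \omega_\theta\, e^{-\mu x}s_\theta(x) + O(e^{-3x/2})$.
\item[(iii)] As $\theta \to 0$, we have $\omega_\theta \to \omega_0 > 0$ and $w_\theta \to w_0$ locally uniformly. The function $w_0$ is positive and strictly decreasing.
\end{enumerate}
\end{Lemma}

\begin{proof}
After a translation, the limit in (i) is zero. The equation for $g(x) = w(x) + cx$ is then
$$g(x) = c\int_{-\infty}^x e^{c(s-1) - g(s-1)}\,ds.$$
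On a half-line far enough to the left, the right-hand side is a contraction on the functions bounded by one. This gives a unique solution $w$, which extends to $\R$ one unit interval at a time and depends continuously on $\theta$.

Let $\theta = 0$, and suppose $w$ has a first zero $x_0$. Let $B$ be the maximum of $e^xw(x)$ on $(-\infty, x_0]$. For all $x \leq x_0$,
$$w(x) \leq e^{-1}\int_{x-1}^{x_0 - 1} w(s)\,ds < Be^{-x},$$
which contradicts the fact that the maximum is attained. So $w$ is positive, and by (\ref{wright}) it decreases strictly to zero.

Write (\ref{wright}) as $w'(x) = -cw(x-1) + cq(x-1)$, where $q = w - 1 + e^{-w} \geq 0$. Note that $q = O(w^2)$ when $w$ is bounded. By the previous paragraph and continuity, there is a fixed unit interval on which $|w|$ is as small as we like for all small $\theta$. Starting (\ref{voc}) from that interval and using Lemma \ref{fund}, we get $|w(x)| \leq Ce^{-0.9x}$, and so $q(x) \leq Ce^{-1.8x}$, for $x \geq 0$. Next let the starting point in (\ref{voc}) tend to $-\infty$. For $x \geq 0$ this gives
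\begin{align*}
w(x) &= c\int_{-\infty}^{x-1}\Phi(x - 1 - s)q(s)\,ds \\
&= c\,a_\theta\int_{\R} e^{-\mu(x-1-s)}s_\theta(x - 1 - s + a_\theta')\,q(s)\,ds + O(e^{-3x/2}).
\end{align*}
The main term equals $e^{-\mu x}(B_1s_\theta(x) + B_2\cos\theta x)$. By dominated convergence, $B_1$ and $B_2$ are continuous at $\theta = 0$, where $B_1 = 2\int e^sq(s)\,ds > 0$. Hence a translation, continuous at $\theta = 0$, removes the cosine term. We call the translated solution $w_\theta$.
\end{proof}

The function $w$ and the constant $\omega$ of the introduction are $w_0$ and $\omega_0$. For small $\theta > 0$ and $L = \pi/\theta$, Lemma \ref{wave} implies that
\begin{equation}\label{wbounds}
w_\theta \geq \varrho/C \ \mbox{ on } (-\infty, L-2], \qquad |w_\theta(x)| \leq C(1+x)\varrho(x) \ \mbox{ for } x \geq 0.
\end{equation}

\section{An exact formula}

\subsection{The law of the eigenvector}

We recall why (\ref{eigen}) has an essentially unique solution; see also \cite{bcoq}. Fix a vertex $o$ on the optimal cycle. Let $x_v$ be the largest value of $\sum(1 - X_{uu'}/W_n)$ over the paths from $o$ to $v$, the sum being over the edges $(u,u')$ of the path. This vector solves (\ref{eigen}).

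Conversely, suppose a vector solves (\ref{eigen}) with some $\lambda > 0$ in place of $W_n$, and let $p(v)$ be a maximizer. Summing along cycles shows that every cycle has mean weight at least $\lambda$, and that the cycles of the map $p$ have mean weight $\lambda$. So $\lambda = W_n$, the only cycle of $p$ is the optimal cycle reversed, and $x_v - x_o$ is the largest value described above. Ties have probability zero, so $p$ is unique. We call $p(v)$ the \emph{parent} of $v$.

Relabel the vertices and choose the additive constant so that $0 = x_1 < \dots < x_n$. Let $R(x) = n - N(x)$ be the number of entries that are at most $x$. A map $p$ is \emph{admissible} if $x_{p(v)} > x_v - 1$ for all $v$. It is \emph{connected} if it has exactly one cycle, and we then write $k(p)$ for the length of that cycle.

\begin{Lemma}\label{exact}
The triple $(nW_n, (x_v), p)$ has density
$$\frac{n!}{c}\Big(\frac{c}{n}\Big)^n k(p)\,\exp\Big(-\frac{c}{n}\int_0^\infty R(s)N(s-1)\,ds\Big)$$
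with respect to $dc\,dx_2\cdots dx_n$ times counting measure on admissible connected maps.
\end{Lemma}

\begin{proof}
Work first with the original labels, and fix a connected map $p$. Put $\lambda = W_n$ and $\phi_v = \lambda x_v$, with $\phi_1 = 0$. The data are $(\lambda, \phi, p)$ exactly when
$$X_{p(v)v} = \lambda + \phi_{p(v)} - \phi_v \ \mbox{ for all } v, \qquad X_{uv} > \lambda + \phi_u - \phi_v \ \mbox{ for } u \neq p(v).$$
Since weights are positive, $p$ must be admissible. Consider the linear map from $(\lambda, \phi)$ to $(X_{p(v)v})_v$. If we omit one vertex $v$ of the cycle, the remaining differences $\phi_{p(v)} - \phi_v$ run along a spanning tree, so they form a volume-preserving system of coordinates for $\phi$. The weights on the cycle add up to $k(p)\lambda$. The Jacobian is therefore $k(p)$. Multiplying the densities of the weights $X_{p(v)v}$ by the probabilities of the inequalities, we obtain
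$$k(p)\exp\Big(-\lambda\sum_{u,v}(1 + x_u - x_v)^+\Big)\,d\lambda\,d\phi.$$
The double sum equals $\int R(s)N(s-1)\,ds$. Finally, $d\lambda\,d\phi = \lambda^n c^{-1}\,dc\,dx$ with $c = n\lambda$, and there are $n!$ orderings.
\end{proof}

\subsection{Cutting the eigenvector}\label{cutsec}

Fix $1 \leq M < n-1$. The vertices with the $M$ largest entries are called \emph{upper}, and the others \emph{lower}. Let $K_n'$ be the number of lower vertices on the optimal cycle. For each $c > 0$ we define an auxiliary model, with law $\P_c$, in four steps.

\medskip\noindent\emph{The lower configuration.} Let $R$ be the counting process with $R(s) = 0$ for $s < 0$ and $R(0) = 1$ which jumps by one at rate
$$\frac{c}{n}\,R(s)N(s-1), \qquad \mbox{where } N = n - R.$$
Stop it at the time $m$ when $N$ reaches $M$. The jump times $0 = x_1 < \dots < x_{n-M} = m$ are the positions of the lower vertices. Denote this configuration by ${\bf x}$. Let $I$ be the set of lower vertices $u$ with $x_u > m - 1$, and put $\delta_u = m - x_u$.

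\medskip\noindent\emph{The upper forest.} Each $u \in I$ starts an independent branching random walk, in which a vertex at $x$ has children at the points of a Poisson process of rate $c$ on $(m, x+1)$. Let $Z_u \in \{0, 1, \dots, \infty\}$ be the number of strict descendants of $u$, and let $Z = \sum_{u \in I}Z_u$. On $\{Z = M\}$, these descendants are the upper vertices.

\medskip\noindent\emph{The lower tree.} Define a Markov chain on the lower vertices together with an absorbing state $\partial$. From $v$, it moves to each lower $u$ with $x_u > x_v - 1$ with probability $1/N(x_v - 1)$, and to $\partial$ with the remaining probability $M/N(x_v - 1)$. Let each lower vertex choose a parent by taking one independent step, and condition on the event that no cycle forms. This gives a tree rooted at $\partial$, which is independent of the upper forest given ${\bf x}$. A vertex whose parent is $\partial$ is an \emph{exit}. The ancestral line of any upper or lower vertex ends at an exit, and the vertices that lead to the same exit form a \emph{cell}.

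\medskip\noindent\emph{Sampling.} On $\{Z = M\}$, draw independent uniform upper vertices $v_1, v_2, \dots$. Let $r$ be the largest index such that $v_1, \dots, v_r$ lie in distinct cells. Let $d_i$ be the number of lower vertices on the ancestral line of $v_i$, and put $\Sigma = d_1 + \dots + d_r$.

\begin{Prop}\label{cut}
For every nonnegative measurable function $\varphi$,
$$\E\Big[\frac{K_n'}{K_n}\,\varphi(nW_n, {\bf x}, K_n')\Big] \geq \Big(1 - \frac{M}{n}\Big)^{M+1} M\int_0^\infty \E_c\Big[\frac{\Sigma}{r}\,\varphi(c, {\bf x}, \Sigma); \, Z = M\Big]\,dc.$$
On the left, ${\bf x}$ denotes the $n - M$ smallest entries of the eigenvector.
\end{Prop}

\begin{proof}
We use twice the following form of the matrix-tree theorem. If the elements of a finite set choose parents independently according to a substochastic matrix $P$, then no cycle forms with probability $\det(\mathrm{Id} - P)$. For deterministic choices this is clear, and the general case follows because the determinant is linear in each row.

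Apply Lemma \ref{exact}, keeping only the maps with no cycle made entirely of upper vertices and none made entirely of lower vertices. The factor $K_n'/K_n$ replaces $k(p)$ by the number $k'(p)$ of lower vertices on the cycle. Under $\P_c$, the density of ${\bf x}$ is
$$(n - M - 1)!\Big(\frac{c}{n}\Big)^{n-M-1}\prod_{v=2}^{n-M}N(x_v - 1)\,\exp\Big(-\frac{c}{n}\int_0^mR(s)N(s-1)\,ds\Big).$$
The lower vertices have $n\prod_{v=2}^{n-M}N(x_v - 1)$ admissible choices of parents, so the sum over these choices is this number times an average over independent uniform choices. After we remove the density of ${\bf x}$, the remaining factor is
$$\frac{n!}{(n-M-1)!}\Big(\frac{c}{n}\Big)^M e^{-\frac{c}{n}\int_m^\infty R(s)N(s-1)\,ds} \ \geq\ n\Big(1 - \frac{M}{n}\Big)^{M+1}\, c^M e^{-c\int_m^\infty N(s-1)\,ds}.$$
Since $\int_m^\infty N(s-1)\,ds = \sum_u(x_u + 1 - m)^+$, the product of the last two factors is the density of the upper forest on $\{Z = M\}$.

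We next find the probability that the uniform choices create no cycle of lower vertices. Every upper vertex is an admissible parent for every lower vertex, so the relevant matrix $P$ is that of the Markov chain above. Write $P = {\bf m}\one^{\sf T} - T$, where ${\bf m}_v = 1/N(x_v - 1)$ and $T_{vu} = {\bf m}_v\one_{\{x_u \leq x_v - 1\}}$. The matrix $T$ is strictly triangular, and $(\mathrm{Id} + T)\one = n{\bf m}$. Therefore
$$\det(\mathrm{Id} - P) = 1 - \one^{\sf T}(\mathrm{Id} + T)^{-1}{\bf m} = 1 - \frac{n - M}{n} = \frac{M}{n}.$$

Given that there is no such cycle, the choices consist of the lower tree, together with an independent uniform upper parent for each exit. Fix the lower tree and the upper forest. A cycle of $p$ is then specified by the upper vertices $v_1, \dots, v_j$ at which it enters successive cells, and these cells are distinct. Such a cycle is present with probability $M^{-j}$, and it contains $d_1 + \dots + d_j$ lower vertices. Let $\rho(v)$ be the fraction of the upper vertices that lie in the cell of $v$. The other exits all choose their next cell with the same probabilities, so their matrix has rank one. They create no further cycle with probability $\rho(v_1) + \dots + \rho(v_j)$. Thus, for any $\Xi \geq 0$, the expectation of $\Xi(k'(p))\one_{\{p \text{ is connected}\}}$ is
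$$\sum_{j \geq 1}\frac{1}{j}\sum_{v_1, \dots, v_j}M^{-j}\big(\rho(v_1) + \dots + \rho(v_j)\big)\,\Xi(d_1 + \dots + d_j),$$
where the inner sum is over vertices in distinct cells. This is the expectation of $\Xi(\Sigma)/r$ over the sampling. Take $\Xi(k) = k\varphi(c, {\bf x}, k)$ and collect the factors.
\end{proof}

\section{Configuration of the entries}\label{configsec}

From now on, let
$$A = \log n, \qquad M = \lfloor A^{100}\rfloor.$$
Fix $z \in \R$, and let $c$ be the value of $nW_n$ that corresponds to $\xi_n = z$ in (\ref{xidef}). Define $\theta$ by (\ref{param}), and put $L = \pi/\theta$ and $J = n\omega_\theta e^{-\mu L}$. As $n \to \infty$,
\begin{equation}\label{LJ}
L = A + b + z + o(1), \qquad J \to \omega e^{-b-z}.
\end{equation}
We work under $\P_c$, and constants may depend on $z$.

\subsection{Below the cut}

We need to know both the positions of the lower vertices and the time the Markov chain takes to be absorbed. Define step functions $H$ and $D = H/N$ on $(-\infty, m]$ as follows. Both vanish to the left of $x_1$, and $H$ jumps by $1 - D(x_v - 1)$ at $x_v$. Equivalently,
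$$D(x_v) - D(x_v-) = \frac{1 + D(x_v-) - D(x_v - 1)}{N(x_v)}.$$
By induction, $D$ is nondecreasing and $N(1 + D)$ is nonincreasing. In particular $0 \leq H \leq n$.

The expected absorption time from $v$ is
\begin{equation}\label{fv}
f_v = 1 + D(m) - D(x_v - 1).
\end{equation}
To see this, note that $N(x)(D(m) - D(x))$ vanishes at $m$ and jumps by $-f_v$ at $x_v$, so it equals $\sum_{x < x_u \leq m}f_u$. Taking $x = x_v - 1$ shows that the numbers (\ref{fv}) solve $f = \one + Pf$, which characterizes the expected absorption times.

We call the lower configuration \emph{good} if, after a translation of the axis and with $y = L - m$,
\begin{align}
\Big|\frac{N(x)}{n(1 - e^{-w_\theta(x)})} - 1\Big| &\leq A^{-40} \qquad \mbox{for all } x \leq m, \label{good1}\\
\Big|\frac{\pi^2(y + \delta)}{L^3}\,D(m - \delta) - 1\Big| &\leq A^{-1/2} \qquad \mbox{for } 0 \leq \delta \leq 2. \label{good2}
\end{align}
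We first record some consequences of (\ref{good1}). Since $N \geq M$ on $(-\infty, m]$ and $nw_\theta(L - 2) = O(1)$, we have $y > 2$. By (\ref{wbounds}), we have $n\varrho(m) \leq CM$, so $y = O(\log A)$. Lemma \ref{wave}(ii) then gives
\begin{equation}\label{Ncut}
N(m - \delta) = J(y + \delta)e^{y + \delta}\big(1 + O(1/A)\big), \qquad 0 \leq \delta \leq 2.
\end{equation}
Taking $\delta = 0$ shows that $y \sim \log M$. It also follows that
\begin{equation}\label{empirical}
\frac{1}{M}\,\#\{u \in I : \delta_u < \delta\} \to e^\delta - 1, \qquad 0 \leq \delta \leq 1.
\end{equation}
If (\ref{good2}) holds as well, then by (\ref{fv}),
\begin{equation}\label{fbounds}
\max_v f_v \leq \frac{CA^3}{y}, \qquad f_u = \frac{A^3}{\pi^2y^2}\big(1 + \delta_u + o(1)\big) \ \mbox{ uniformly in } u \in I.
\end{equation}

\begin{Prop}\label{lower}
The lower configuration is good with probability tending to one.
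\end{Prop}

\begin{proof}
Wait until $R$ reaches $\lceil\sqrt n\rceil$. Translate the axis so that this happens at the first point $x'$ where $w_\theta = \log(n/\lceil\sqrt n\rceil)$. Then $x'$ is deterministic and $-CA \leq x' \leq 0$. Put $Y = \log(n/R)$ on $[x', m]$ and $Y = w_\theta$ to the left of $x'$, and let $g = Y - w_\theta$. Let $x''$ be the first point where $nw_\theta = M/2$, so that $x'' < L - 2$. Let $\sigma$ be the smallest of $m$, $x''$, and $\inf\{x : |g(x)| > \varrho(x)\}$.

The process $Y$ jumps by $-\log(1 + 1/R(x))$ at rate $cR(x)N(x-1)/n$. Also $N(x-1)/n = 1 - e^{-Y(x-1)}$, except for an error $O(n^{-1/2})$ when $x < x' + 1$. Subtracting (\ref{wright}), we get
$$dg(x) = -c\,\beta(x)g(x-1)\,dx + dE(x), \qquad \beta(x) = \int_0^1e^{-w_\theta(x-1) - sg(x-1)}\,ds.$$
Here $E$ is a martingale plus a drift. Apart from the error just mentioned, the drift and the rate of growth of the predictable quadratic variation are both at most $CN(x-1)/(nR(x))$. Up to time $\sigma$, the coefficient $\beta$ satisfies the hypothesis of Lemma \ref{perturb}, by Lemma \ref{wave}. We claim that for $x < \sigma$,
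\begin{equation}\label{noise}
\frac{N(x-1)}{nR(x)} \leq \frac{CA^2}{M}\,\varrho(x)^2.
\end{equation}
For $x \leq 0$, the left-hand side is at most $n^{-1/2}$. For $x > 0$, we have $R(x) \geq n/C$ and $N(x-1) \leq CAn\varrho(x)$ by (\ref{wbounds}). We also have $M/2 \leq nw_\theta(x) \leq CAn\varrho(x)$, and (\ref{noise}) follows.

By Doob's Inequality, the martingale stopped at $\sigma$ oscillates by more than $A^3M^{-1/2}\varrho(j)$ on $[j, j+1]$ with probability at most $CA^{-4}$. There are $O(A)$ such intervals. Thus, with probability tending to one, Lemma \ref{perturb} applies with $\varepsilon = CA^3M^{-1/2}$ and gives
$$|g| \leq CA^{-45}\varrho \qquad \mbox{on } [x', \sigma].$$
On this event, $\sigma$ is not the time at which $|g|$ exceeds $\varrho$. Nor is it $x''$, since (\ref{wbounds}) would then give $N(x'') \leq nY(x'') < M$. So $\sigma = m$, and (\ref{good1}) follows from (\ref{wbounds}). For $x < x'$ there is nothing more to prove, because both $N(x)/n$ and $1 - e^{-w_\theta(x)}$ are $1 - O(n^{-1/2})$.

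We turn to (\ref{good2}). Let $h = H/n$, so that $0 \leq h \leq 1$. Since $dH(x) = (1 - D(x-1))\,dR(x)$, for $x > 0$ we have
$$dh(x) = c\,\frac{R(x)}{n}\Big(\frac{N(x-1)}{n} - h(x-1)\Big)dx + d\mathcal{M}(x),$$
where $\mathcal{M}$ is a martingale. Let $\sigma'$ be the smaller of $\sigma$ and the first time $D$ exceeds $A^4$. Up to $\sigma'$, the predictable quadratic variation of $\mathcal{M}$ grows at rate at most $CA^{10}\varrho^2/M$, by (\ref{noise}). So, with probability tending to one, the stopped martingale oscillates by at most $\varrho(j)$ on each interval $[j, j+1]$.

Put $\bar w(x) = \omega_\theta e^{-\mu x}s_\theta(x)$. Let $h_0(x) = 0$ for $x \leq 0$, and for $x > 0$ let
$$h_0(x) = c\int_0^x\Phi(x-s)\,\bar w(s-1)\,ds.$$
Then $h_0'(x) = -ch_0(x-1) + c\bar w(x-1)$ and $|h_0(x)| \leq C(1+x)^3\varrho(x)$. The difference $h - h_0$ satisfies the equation of Lemma \ref{perturb} from $x_0 = 0$, with $\beta = R/n$ and
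$$dE(x) = c\,(1 - \beta(x))\,h_0(x-1)\,dx + c\Big(\beta(x)\frac{N(x-1)}{n} - \bar w(x-1)\Big)dx + d\mathcal{M}(x).$$
By (\ref{good1}) and Lemma \ref{wave}(ii), we have $1 - \beta(x) \leq C(1+x)\varrho(x)$, and both drift terms are $O(\varrho(x))$. Lemma \ref{perturb} therefore gives $|h - h_0| \leq CA^2\varrho$ on $[0, \sigma']$. In particular $D \leq CA^3$ there, so $\sigma' = m$.

It remains to evaluate $h_0$. Using Lemma \ref{fund} and $ce^\mu = 1 + O(\theta^2)$, for $0 \leq x \leq L$ we get
$$\frac{e^{\mu x}h_0(x)}{\omega_\theta} = 2\int_0^xs_\theta(x-s)s_\theta(s)\,ds + O(A^2) = \frac{\sin\theta x - \theta x\cos\theta x}{\theta^3} + O(A^2).$$
When $L - x = O(\log A)$, this equals $L^3/\pi^2 + O(A^2)$. At $x = m - \delta$ we also have $e^{\mu x}N(x)/(n\omega_\theta) = (y + \delta)(1 + O(1/A))$. Dividing gives (\ref{good2}).
\end{proof}

\subsection{Above the cut}

In this subsection and in Proposition \ref{mainprop}, we condition on the lower configuration. Limits are taken along an arbitrary sequence of good configurations, so they are uniform over good configurations. The scale of the fluctuations of $Z$ is
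$$a = \frac{eM}{2y^2}.$$

For $t > 0$ and $\delta \leq 1$, let $e^{-\psi_t(\delta)}$ be the Laplace transform at $t$ of the number of strict descendants of a vertex at $m - \delta$. Conditioning on the children gives
$$\psi_t(\delta) = c\int_{\delta - 1}^0\big(1 - e^{-t - \psi_t(s)}\big)\,ds.$$
So $\chi = t + \psi_t$ solves (\ref{wright}) on $(-\infty, 1)$, with $\chi(1) = t$ and $\chi > t$ elsewhere. It grows at least linearly as $\delta \to -\infty$, and hence $\chi(\delta) + c\delta$ converges. By Lemma \ref{wave}(i),
\begin{equation}\label{psiwave}
\psi_t(\delta) = w_\theta(\eta_t - 1 + \delta) - t,
\end{equation}
where $\eta_t$ is the first point at which $w_\theta = t$. By Lemma \ref{wave}(ii),
\begin{equation}\label{wsmall}
w_\theta(x) = \omega_\theta\,xe^{-x}\big(1 + O(A^{-1} + e^{-x/2})\big), \qquad 1 \leq x \leq 3\log M.
\end{equation}
Let $t_0$ be a small constant. For large $n$ and $1/M \leq t \leq 2t_0$, we have $\eta_t \asymp \log(1/t)$ and $\eta_t \leq 2\log M$, and
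\begin{equation}\label{psiexp}
\frac{\psi_t(\delta)}{t} = e^{1-\delta}\Big(1 - \frac{1-\delta}{\eta_t}\Big) - 1 + O\big(A^{-1} + e^{-\eta_t/2}\big), \qquad 0 \leq \delta \leq 1.
\end{equation}

\begin{Lemma}\label{laplace}
Let $\Theta(s) = \log\E_c[e^{-s(Z - M)/a}]$. For each $s > 0$, we have $\Theta(s) \to s\log s + zs$.
\end{Lemma}

\begin{proof}
Put $t = s/a$ and $\eta = \eta_t$. The number of $u \in I$ with $\delta_u < \delta$ is $N(m - \delta) - M$. So (\ref{psiwave}) gives
$$\Theta(s) = tM - \sum_{u \in I}\psi_t(\delta_u) = Mw_\theta(\eta - 1) + \int_0^1w_\theta'(\eta - 1 + \delta)N(m - \delta)\,d\delta.$$
Both terms on the right are $O(tM) = O(y^2)$, so relative errors $O(1/A)$ can be ignored. With such errors, we may replace $w_\theta'(x)$ by $-e^{-1}w_\theta(x-1)$ and use (\ref{Ncut}) and (\ref{wsmall}). Writing $\Delta = \eta - 1 - y$, we obtain
\begin{align*}
\Theta(s) &= J\omega_\theta e^{-\Delta}\Big(y(y + \Delta) - \int_0^1(y + \delta)(y + \Delta + \delta - 1)\,d\delta\Big) + o(1) \\
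&= \frac{J\omega_\theta}{2}\,e^{-\Delta}\Big(\frac13 - \Delta\Big) + o(1).
\end{align*}
On the other hand, $t \sim \omega\eta e^{-\eta}$, $\eta \sim y$, and $M \sim Jye^y$. Hence $s = at \sim J\omega e^{-\Delta}/2$, and
$$\Theta(s) = s\Big(\log s + \frac13 - \log\frac{J\omega}{2}\Big) + o(1).$$
By (\ref{LJ}) and the definition of $b$, we have $\log(J\omega/2) \to 1/3 - z$.
\end{proof}

The next lemma is the local limit theorem. Its second half follows the classical argument of Gnedenko.

\begin{Lemma}\label{llt}
We have $\P_c(Z = M) \leq C/a$. Moreover, for each $\ell > 0$, with $\tau = \ell/a$,
$$a\,\E_c\Big[\prod_{u \in I}(1 + \tau Z_u)e^{-\tau Z_u}; \, Z = M\Big] \to G_\ell(z).$$
\end{Lemma}

\begin{proof}
Let $\Pi$ denote the product, taken to be zero if $Z = \infty$. Write $\dot\psi_t$ for the derivative of $\psi_t$ in $t$. For $s > -\ell$ and $t = (s + \ell)/a$,
\begin{equation}\label{tilt}
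\E_c\big[\Pi\,e^{-s(Z-M)/a}\big] = e^{\Theta(s + \ell) - \tau M}\prod_{u \in I}\big(1 + \tau\dot\psi_t(\delta_u)\big).
\end{equation}
By concavity and (\ref{psiexp}), we have $0 \leq \dot\psi_t \leq \psi_t/t \leq C$ on $[0,1]$. The logarithm of the product in (\ref{tilt}) is therefore
$$\tau\sum_{u \in I}\dot\psi_t(\delta_u) + O(M/a^2) = \tau M - \ell\,\Theta'(s + \ell) + o(1).$$
The functions $\Theta$ are convex, so their derivatives converge as well. Thus (\ref{tilt}) tends to $e^{-\ell}(s + \ell)^se^{zs}$. By the continuity theorem for moment generating functions, the law of $(Z - M)/a$, weighted by $\Pi$, converges weakly to the measure with density $G_\ell(z + \cdot)$.

To make this convergence local, we bound the Fourier transform. The variable $Z$ is compound Poisson. Let $(\nu_k)$ be its L\'evy measure on $\{1, 2, \dots, \infty\}$. For $1/M \leq t \leq t_0$, formula (\ref{wsmall}) gives $\eta_t - \eta_{2t} \asymp 1$. So by (\ref{psiexp}) and (\ref{empirical}),
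\begin{equation}\label{second}
\sum_k\min\{1, tk\}^2\nu_k \asymp \sum_k(1 - e^{-tk})^2\nu_k = \sum_{u \in I}\big(2\psi_t(\delta_u) - \psi_{2t}(\delta_u)\big) \asymp \frac{Mt}{\log^2(1/t)}.
\end{equation}
Use the upper bound at $t = 1/j$ and the lower bound at $t = 1/(\varepsilon j)$. For $1/(\varepsilon t_0) \leq j \leq M$, this gives
$$\frac{M}{C\varepsilon j\log^2j} \leq \frac{1}{\varepsilon^2j^2}\sum_{k \leq j}k^2\nu_k + \frac{CM}{j\log^2j}.$$
Fixing $\varepsilon$ small, we conclude that $\sum_{k \leq j}k^2\nu_k \geq C'aj$ in this range. Also $\nu_1 \geq C'M$, because a child of a vertex in $I$ has no children with probability at least $e^{-2c}$. Hence, for $1/a \leq |\vartheta| \leq \pi$,
$$\sum_{k < \infty}\nu_ke^{-\tau k}(1 - \cos k\vartheta) \geq C'a|\vartheta|.$$
Here we keep only the terms $k \leq 1/|\vartheta|$ if $|\vartheta| \leq \varepsilon t_0$, and only the term $k = 1$ otherwise.

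Since $|\dot\psi_{\tau + i\vartheta}| \leq \dot\psi_\tau$ and $\Pi \leq 1$, the product formula (\ref{tilt}) with $s = ia\vartheta$ now shows that
$$\big|\E_c[\Pi\,e^{-i\vartheta Z}]\big| \leq Ce^{-C'a|\vartheta|}, \qquad |\vartheta| \leq \pi.$$
The same bound holds with $\one_{\{Z < \infty\}}$ in place of $\Pi$. Both assertions follow from Fourier inversion on $\mathbb{Z}$ and dominated convergence.
\end{proof}

\begin{Lemma}\label{lln}
For each $\varepsilon > 0$,
$$\P_c\Big(Z = M, \ \Big|\frac1M\sum_{u \in I}(1 + \delta_u)Z_u - \frac{e}{2}\Big| > \varepsilon\Big) = o(1/a).$$
\end{Lemma}

\begin{proof}
Let $F(\delta)$ be either $1 + \delta$ or $2 - \delta$, and put $\bar F = \int_0^1F(\delta)(e - e^\delta)\,d\delta$. The two values of $\bar F$ are $e/2$ and $3 - e/2$. By (\ref{psiexp}) and (\ref{empirical}),
$$\E_c\Big[\exp\Big(-\frac1a\sum_{u \in I}F(\delta_u)Z_u\Big)\Big] = \exp\Big(-\frac{M}{a}\big(\bar F + o(1)\big)\Big).$$
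By Markov's Inequality, $\sum_uF(\delta_u)Z_u \leq (\bar F - \varepsilon)M$ has probability at most $e^{-(\varepsilon - o(1))M/a}$. This is $o(1/a)$ because $M/a \asymp \log^2M$. On $\{Z = M\}$ the two sums add up to $3M$, so the two one-sided bounds give the result.
\end{proof}

\section{Weight and length of the cycle}

\subsection{The birthday problem}

We keep the setting of Section \ref{configsec}. The variables $r$ and $\Sigma$ were defined in Section \ref{cutsec}.

\begin{Prop}\label{mainprop}
Let $0 < \ell_1 < \ell_2$. Along any sequence of good configurations,
$$\liminf_{n \to \infty}\ \frac{\pi^2M}{A^3}\,\E_c\Big[\frac{\Sigma}{r}; \ \ell_1 < \frac{\pi^2\Sigma}{A^3} < \ell_2, \ Z = M\Big] \geq G_{\ell_1}(z) - G_{\ell_2}(z).$$
\end{Prop}

\begin{proof}
Let $\Lambda = M/a = 2y^2/e$, which tends to infinity. On $\{Z = M\}$, draw the samples $v_i$ at the times of a Poisson process of rate $\Lambda$. Let $u_i \in I$ be the root of the upper tree that contains $v_i$, and let $S$ be the first time at which a root is drawn for the second time. Given the forest, the roots $u$ are drawn at independent Poisson times with rates $Z_u/a$. So Lemma \ref{llt} says that $a\,\P_c(S > \ell, Z = M) \to G_\ell(z)$. For small $\varepsilon > 0$, it follows that
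\begin{equation}\label{Slimit}
a\,\P_c(\ell_1 + \varepsilon < S \leq \ell_2 - \varepsilon, \ Z = M) \to G_{\ell_1 + \varepsilon}(z) - G_{\ell_2 - \varepsilon}(z).
\end{equation}

By Lemma \ref{lln}, after discarding an event of probability $o(1/a)$, we may assume that $\sum_u(1 + \delta_u)Z_u = (e/2 + o(1))M$. Condition on such a forest with $Z = M$. From each $u_i$, run an independent copy of the Markov chain, and let $\tilde d_i$ be its absorption time. The $\tilde d_i$ are independent and identically distributed. By (\ref{fbounds}), their mean is
$$\bar d = \frac1M\sum_{u \in I}Z_uf_u \sim \frac{e}{2}\cdot\frac{A^3}{\pi^2y^2} = \frac{A^3}{\pi^2\Lambda}.$$
By the Markov property, their second moment is at most $2\bar d\max_vf_v \leq CA^6/(\Lambda y)$. Kolmogorov's Inequality therefore shows that, with conditional probability $1 - o(1)$, the following holds uniformly in $\ell \leq \ell_2$: the number of samples drawn by time $\ell$ is $(\ell + o(1))\Lambda$, and the sum of their $\tilde d_i$ is $(\ell + o(1))A^3/\pi^2$.

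In that case, the chains started by time $\ell_2$ take fewer than $A^4$ steps in total. Each step lands on any given lower vertex with probability at most $1/M$. So, apart from a further event of probability $O(A^8/M)$, no step lands on one of the roots drawn by time $\ell_2$ or on a lower vertex already visited.

We now use Wilson's theorem \cite{wilson}. It states that the lower tree can be generated by running the chain from successive starting points, in any order, stopping each run when it meets the tree built so far and erasing its loops. Start with $u_1, u_2, \dots$, and use the chains above. Suppose that $S \leq \ell_2$ and that none of the exceptional events occurs. The chains started strictly before $S$ are then disjoint and have no loops. So they are the ancestral lines of the $u_i$, and they end at distinct exits. The sample drawn at time $S$ lies in a cell that has already appeared. Hence $r$ is the number of samples drawn strictly before $S$, and $d_i = \tilde d_i$ for $i \leq r$. On the event in (\ref{Slimit}), we obtain
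$$\frac{\pi^2\Sigma}{A^3} = S + o(1), \qquad \frac{\pi^2M}{A^3}\cdot\frac{\Sigma}{r} \sim \frac{M}{\Lambda} = a.$$
The exceptional events have conditional probability $o(1)$, uniformly in the forest, and $\P_c(Z = M) \leq C/a$. Their total probability is therefore $o(1/a)$. The result follows from (\ref{Slimit}) on letting $\varepsilon \to 0$.
\end{proof}

\subsection{Proofs of Theorems \ref{weightthm}, \ref{lengththm}, and \ref{profilethm}}

We return to the random graph. Let $\zeta_n' = \pi^2K_n'/A^3$. Let $\mathcal{G}_n$ be the event that the $n - M$ smallest entries of the eigenvector form a good configuration for the parameter $c = nW_n$.

Fix $0 < \ell_1 < \ell_2$. Apply Proposition \ref{cut} and change variables from $c$ to $z$, which gives $|dc| = \pi^2e^{-1}A^{-3}\,dz$. Note that $(1 - M/n)^{M+1} \to 1$. By Propositions \ref{lower} and \ref{mainprop}, there are functions $q_n \geq 0$ such that for all Borel sets $B$,
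\begin{equation}\label{final}
\E\Big[\frac{K_n'}{K_n}; \ \mathcal{G}_n, \ \xi_n \in B, \ \ell_1 < \zeta_n' < \ell_2\Big] \geq \int_Bq_n(z)\,dz,
\end{equation}
and for every $z$,
\begin{equation}\label{final2}
\liminf_{n \to \infty}q_n(z) \geq e^{-1}\big(G_{\ell_1}(z) - G_{\ell_2}(z)\big).
\end{equation}
If $B$ is bounded and $n$ is large, then $\{\xi_n \in B\} \subset \cE_n$.

\begin{proof}[Proof of Theorem \ref{weightthm}]
Let $g_n$ be the conditional density of $\xi_n$ given $\cE_n$. Since $K_n' \leq K_n$, it follows from (\ref{MW}), (\ref{final}), and (\ref{final2}) that $\liminf g_n \geq G_{\ell_1} - G_{\ell_2}$ almost everywhere. By dominated convergence,
$$\limsup_{n \to \infty}\int(G_0 - g_n)^+ \leq \int(G_0 - G_{\ell_1} + G_{\ell_2}) = 1 - e^{-\ell_1} + e^{-\ell_2}.$$
Let $\ell_1 \to 0$ and $\ell_2 \to \infty$. Both $g_n$ and $G_0$ are probability densities, so $g_n \to G_0$ in $L^1$. By (\ref{joint}), $G_0$ is the density of Landau's distribution.
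\end{proof}

\begin{proof}[Proof of Theorem \ref{lengththm}]
For bounded $B$, equations (\ref{MW}), (\ref{final}), and (\ref{final2}) and Fatou's Lemma give
\begin{equation}\label{fatou}
\liminf_{n \to \infty}\E\Big[\frac{K_n'}{K_n}\,\one_{\mathcal{G}_n}\one_{\{\xi_n \in B, \ \ell_1 < \zeta_n' < \ell_2\}}\,\Big|\,\cE_n\Big] \geq \P(\xi \in B, \ \ell_1 < \zeta \leq \ell_2).
\end{equation}
The right-hand side can be made arbitrarily close to one. Therefore, conditionally on $\cE_n$, the ratio $K_n'/K_n$ tends to one in probability and $\mathcal{G}_n$ has probability tending to one. Inequality (\ref{fatou}) also shows that every rectangle in $\R \times (0, \infty)$ receives asymptotically at least its mass under the law of $(\xi, \zeta)$. So $(\xi_n, \zeta_n')$ converges in distribution to $(\xi, \zeta)$, and hence so does $(\xi_n, \zeta_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profilethm}]
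By the two preceding proofs, we may assume that $\mathcal{G}_n$ occurs and that $\xi_n$ lies in a bounded set. Then (\ref{good1}) holds after some translation, with $L = A + O(1)$ and $m = L - O(\log A)$. By Lemma \ref{wave}(iii), this translation differs by $o(1)$ from the one in the statement, and the first limit follows. For the second, Lemma \ref{wave}(ii) and $\mu = 1 + O(A^{-2})$ give
$$N(tA) \sim n\,w_\theta\big(tA + o(1)\big) \sim n\,\omega\,e^{-tA}\,\frac{A}{\pi}\sin(\pi t). \qedhere$$
\end{proof}

\end{document}
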